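\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsthm,amssymb}
\usepackage[mathscr]{eucal}
\usepackage[margin=1.1in]{geometry}
\allowdisplaybreaks

\newcommand{\cC}{\mathscr{C}}
\newcommand{\cZ}{\mathscr{Z}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cN}{\mathscr{N}}
\newcommand{\oC}{\mathbb{C}}
\newcommand{\oZ}{\mathbb{Z}}
\newcommand{\oN}{\mathbb{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Gr}{\mathsf{Gr}}
\newcommand{\KK}{\mathsf{K}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\EE}{\mathsf{E}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Nat}{\operatorname{Nat}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\coev}{\mathrm{coev}}
\newcommand{\bref}[1]{\textbf{\textup{\ref{#1}}}}
\renewcommand{\geq}{\geqslant}
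\renewcommand{\leq}{\leqslant}

\numberwithin{equation}{section}
\swapnumbers
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{Lemma}[subsection]{Lemma}

\begin{document}

\title[Jordan cells and higher indicators]{Jordan cells, higher
  indicators, and nonsemisimple modular categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We prove that nonsemisimplicity forces logarithms. In a finite
  modular tensor category over $\oC$, the twist is diagonalizable on a
  block only if the block is semisimple. For a simple self-dual
  $C_2$-cofinite vertex operator algebra with a rigid module category,
  $L_0$ therefore has a Jordan cell in every nonsemisimple block, and
  the algebra is rational if and only if its torus amplitudes are free
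  of $\log q$. The same mechanism shows that a finite-dimensional Hopf
  algebra of finite exponent in characteristic zero is semisimple,
  which answers a question of Etingof and Gelaki. When the cohomology
  of the category is finitely generated and even, we show that some
  Jordan cell has size at least one plus half the Krull dimension of
  the cohomology ring.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Two different properties of a conformal field theory go under the name
``logarithmic.'' One is that the representation category of the chiral
algebra is not semisimple. The other, which gave the subject its
name~\cite{Gu}, is that $L_0$ has Jordan cells, so that logarithms
occur in correlation functions and powers of $\tau$ occur in modular
transformations. The second property obviously implies the first. The
converse is commonly taken for granted, but to our knowledge it has
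only been verified model by model.

In this paper, we prove the converse for all models whose
representation category is a finite modular tensor category, and we
prove it block by block. No formal argument with abelian or ribbon
categories can give this. The representations of a finite supergroup
form a nonsemisimple ribbon category with trivial twist. The double of
$\oZ/p$ in characteristic $p$ gives a nonsemisimple \emph{modular}
category whose twist has finite order. Accordingly, our proof uses both
the nondegeneracy of the braiding and arithmetic in characteristic
zero. The method is outlined in~\bref{sec:technical} and the theorems
are stated in~\bref{sec:results}. We first recall where the problem
comes from.

\subsection{Logarithmic conformal field theory background}
The characters of the triplet $(p,1)$ models transform under
$SL(2,\oZ)$ with coefficients linear in $\tau$, and $L_0$ has Jordan
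cells of size two on their reducible projective
modules~\cite{Fl,FGST,FGST2}. Semikhatov found polynomials of degree
two in the logarithmic $\widehat{s\ell}(2)_k$ and parafermion models.
He proposed that such degrees reflect the sizes of Jordan cells, and
that they can be used to probe models whose representation theory is
unknown~\cite{S}. For this to be a reliable diagnostic, one must know
that a nonsemisimple model cannot hide by having no Jordan cells at
all.

Miyamoto~\cite{Mi} showed that the torus amplitudes of a $C_2$-cofinite
algebra are spanned by pseudotraces, and Gui and Zhang~\cite{GZ}
determined the space of these amplitudes. McRae~\cite{McR} obtained
rationality criteria, such as semisimplicity of the Zhu algebra; see
also~\cite{WY} for the relation between rationality and modular
invariance. But a pseudotrace annihilated by the nilpotent part of
$L_0$ contains no logarithm, and hence the absence of logarithms is a
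priori much weaker than the absence of pseudotraces. In examples, Jordan
cells are produced by explicit constructions, such as those
in~\cite{AM,AV}. We refer to~\cite{CG} for the general picture of
logarithmic models and modular tensor categories.

The same problem is known in the theory of Hopf algebras. Etingof and
Gelaki~\cite{EG}, following Kashina~\cite{Ka}, introduced the exponent
of a finite-dimensional Hopf algebra and identified it with the order of
the monodromy matrix of the Drinfeld double. They asked whether a finite
exponent implies semisimplicity in characteristic zero. This is known
under additional structural assumptions, for example of Chevalley
type~\cite{LZ}.

\subsection{Technical issues}\label{sec:technical}
We study the trace of the cyclic rotation on $\Hom(P^{\otimes n},\one)$,
the $n$th Frobenius--Schur indicator of $P$, for \emph{projective} $P$.
It is evaluated in two ways.
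\begin{itemize}
\item[--] First, the trace is represented by a curve on the torus.
  Interchanging the two cycles turns a rotation of $n$ strands into the
  $n$th power of a single operator built from the twist. If the twist
  has no Jordan cells, the indicator is therefore periodic in~$n$.
\item[--] Second, if $n=p$ is prime, the rotation has order dividing
  $p$, and its trace is congruent to $\dim\Hom(P^{\otimes p},\one)$.
  Modulo $p$, this dimension is additive in $P$ and vanishes on
  nilpotent virtual projectives when $p$ is large.
\end{itemize}
Periodicity and Dirichlet's theorem carry this vanishing back to $n=1$,
where it is false unless the category is semisimple. To isolate one
block, we insert two more lines, one in each of the solid tori bounded
by the torus. We then need to know that Hopf links separate the blocks,
which is proved in Appendix~\bref{app:blocks}.

In the semisimple case, the first evaluation is Bantay's
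formula~\cite{Ba}, an instance of the modular equivariance of indicators
of Ng and Schauenburg~\cite{NS}. Congruences for the traces of rotations
were used to prove Cauchy-type theorems in~\cite{KSZ}. Indicators of
nonsemisimple Hopf algebras were studied in~\cite{KMN,Sh1}. Our form of
the first evaluation requires neither semisimplicity nor an $S$-matrix.

\subsection{Results}\label{sec:results}
\subsubsection{Notation}
Throughout, $\cC$ is a braided finite tensor category over
$\oC$~\cite{EGNO}; in particular, it is rigid and its unit $\one$ is
simple. The braiding $c$ is assumed to be nondegenerate
(see~\bref{app:coend}), and
\begin{equation*}
  m_{X,Y}=c_{Y,X}\,c_{X,Y}
\end{equation*}
is the monodromy. We call $\cC$ \emph{modular} if it also has a ribbon
twist~$\theta$. We write $XY$ for $X\otimes Y$ and $P^n$ for
$P^{\otimes n}$.

The simple objects are $L_i$, with projective covers $P_i$. The algebra
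of endomorphisms of the identity functor is $\cZ$. Its primitive
idempotents $e_b$ are the projectors on the blocks $b$ of~$\cC$.

\subsubsection{Background}
By Etingof's form of Vafa's theorem~\cite{E}, there is an integer
$N\geq1$ such that $m^N$, and $\theta^N$ in the modular case, are
unipotent on all objects. We fix such an~$N$. The monodromy or the twist
is thus diagonalizable if and only if it has finite order.

\begin{thm}\label{thm:blocks}
  Let $\cC$ be modular and let $b$ be a block of $\cC$. If $\theta$ is
  diagonalizable on all objects of $b$, then $b$ is semisimple. In
  particular, if $\cC$ is not semisimple, then $\theta$ has a nontrivial
  Jordan cell in the block of~$\one$.
\end{thm}

We let $h$ denote the largest size of a Jordan cell of the twist, that
is, the least integer such that $(\theta^N-1)^h=0$ in~$\cZ$.

\begin{cor}\label{cor:voa}
  Let $V$ be an $\oN$-graded, simple, self-contragredient,
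  $C_2$-cofinite vertex operator algebra whose tensor category of
  grading-restricted generalized modules is rigid. Then:
  \begin{enumerate}
  \item $L_0$ has a nontrivial Jordan cell in every nonsemisimple block;
  \item the highest power of $\tau$ in the $q$-expansions of the torus
    amplitudes of $V$ is $h-1$, where $h$ is the largest size of a
    Jordan cell of~$L_0$;
  \item $V$ is rational if and only if $L_0$ is diagonalizable on the
    vacuum block, and if and only if no torus amplitude involves
    $\log q$.
  \end{enumerate}
\end{cor}

Rigidity is expected to follow from the other assumptions on $V$
(see~\cite{CG}), but it is a hypothesis here. The next theorem does not
require a twist.

\begin{thm}\label{thm:exponent}
  A nondegenerate braided finite tensor category over $\oC$ whose
  monodromy has finite order is semisimple. In particular, a
  finite-dimensional Hopf algebra of finite exponent over a field of
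  characteristic zero is semisimple. This holds for the exponent as
  defined in~\cite{EG} and also for the exponent as defined
  in~\cite{Ka}.
\end{thm}

We finally estimate the size of the cells. We say that $\cC$ has
\emph{finitely generated cohomology} if $R=\Ext^\bullet(\one,\one)$ is a
finitely generated algebra and each $\Ext^\bullet(\one,X)$ is a finitely
generated $R$-module. Etingof and Ostrik conjectured that this always
holds~\cite{EO}. Let $\varkappa$ be the Krull dimension of $R$, and let
\begin{equation*}
  \pi_X(t)=\sum_{s\geq0}t^s\dim\Ext^s(\one,X).
\end{equation*}

\begin{thm}\label{thm:size}
  Let $\cC$ be modular, with finitely generated cohomology. Suppose that
  for some $X$, the rational function $\pi_X(t)$ has a pole of order
  $\varkappa$ at $t=-1$. Then
  \begin{equation*}
    h\geq1+\frac{\varkappa}{2}.
  \end{equation*}
\end{thm}

The function $\pi_{\one}$ always has a pole of order $\varkappa$ at
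$t=1$, and hence the assumption holds whenever $R$ lies in even degrees.
The bound is attained for the triplet models, where $\varkappa=h=2$
\cite{FGST2}. It is also attained for $d$ pairs of symplectic
fermions~\cite{Ru}, where $R$ is the even part of a polynomial ring in
$2d$ variables and $h=d+1$.

\subsubsection*{Plan of the paper}
The trace formula for the indicators is derived in
Sec.~\bref{sec:trace}. We use it to prove the existence of Jordan cells
in Sec.~\bref{sec:existence} and to bound their size in
Sec.~\bref{sec:size}. Standard facts about tensor categories are
collected in Appendix~\bref{app:conv}. The lemma on Hopf links and
blocks is proved in Appendix~\bref{app:blocks}.

\section{The trace formula}\label{sec:trace}
In this section, $\cC$ is modular. We express the traces of rotations
through the powers of one operator. The right and left partial traces
$\tr$ and $\tr'$ and the Hopf links $\HH_X\in\cZ$ are recalled in
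Appendix~\bref{app:conv}.

\subsection{Two ways to close a morphism}
We fix a projective object $W$ and let $\Nat(W)$ be the algebra of
natural endomorphisms of the functor $Y\mapsto WY$. A morphism
$g\in\End(WQ)$ can be closed along either of its two lines. Closing $Q$
around a test object $Y$ gives $\EE(g)\in\Nat(W)$:
\begin{equation}\label{E-def}
  \EE(g)_Y=\tr_Q\beta(g),\qquad
  \beta(g)=(1_W\otimes c_{Q,Y})(g\otimes1_Y)(1_W\otimes c_{Y,Q})
  \in\End(WYQ).
\end{equation}
Closing $W$ gives an endomorphism of $Q$, and hence the number
\begin{equation*}
  \lambda(g)=\Tr\bigl(\tr'_Wg\bigm|\Hom(Q,\one)\bigr).
\end{equation*}

We call a family of linear maps $F$ from the spaces $\End(WQ)$, with $Q$
projective, to a fixed vector space \emph{cyclic} if
\begin{equation*}
  F\bigl((1_W\otimes a)g\bigr)=F\bigl(g(1_W\otimes a)\bigr)
  \quad\text{for all}\quad g:WQ\to WQ',\quad a:Q'\to Q.
\end{equation*}
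Both $\EE$ and $\lambda$ are cyclic, by the naturality of the braiding
and the cyclicity of traces.

\begin{lemma}\label{lemma:closing}
  Every element of $\Nat(W)$ is $\EE(g)$ for some $g\in\End(WG)$, where
  $G$ is a projective generator. Every cyclic family factors
  through~$\EE$. In particular, there is a linear functional $\ell_W$ on
  $\Nat(W)$ such that
  \begin{equation*}
    \lambda(g)=\ell_W(\EE(g))
  \end{equation*}
  for all projective $Q$ and all $g\in\End(WQ)$.
\end{lemma}

\begin{proof}
  For a projective $Q$, we write $1_Q=\sum_ia'_ia_i$ with $a_i:Q\to G$
  and $a'_i:G\to Q$. Every cyclic family takes the same value on $g$ and
  on $\sum_i(1\otimes a_i)g(1\otimes a'_i)\in\End(WG)$. It therefore
  suffices to show that $\EE$ induces a bijection
  \begin{equation}\label{E-bij}
    \End(WG)\big/\bigl[1_W\otimes\End(G),\End(WG)\bigr]\longrightarrow
    \Nat(W).
  \end{equation}

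  The coend $\cF$ is the quotient of $G^*G$ by the images of the maps
  $a^*\otimes1-1\otimes a$, $a\in\End(G)$ (see~\bref{app:coend}).
  Because $W$ is projective, the functor $\Hom(W,W\otimes-)$ is exact.
  Hence, the left-hand side of~\eqref{E-bij} is identified with
  $\Hom(W,W\cF)$ by
  \begin{equation*}
    g\mapsto\hat g=
    \bigl(1_W\otimes\iota_G\,c_{G,G^*}(\theta_G\otimes1)\bigr)
    (g\otimes1_{G^*})(1_W\otimes\coev_G).
  \end{equation*}
  By the universal property of $\cF$, the right-hand side is identified
  with $\Hom(W\cF,W)$: an element $f$ corresponds to the dinatural
  family $(1_W\otimes\ev_Y)(f_{Y^*}\otimes1_Y)$.

  Let $\Omega_Y:\cF Y\to Y$ be defined by
  $\Omega_Y(\iota_Q\otimes1_Y)=(\ev_Q\otimes1_Y)(1_{Q^*}\otimes m_{Q,Y})$.
  Sliding $g$ below both crossings with $Y$ in~\eqref{E-def} gives
  $\EE(g)_Y=(1_W\otimes\Omega_Y)(\hat g\otimes1_Y)$. The
  map~\eqref{E-bij} thus becomes
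  \begin{equation*}
    \Hom(W,W\cF)\to\Hom(W\cF,W),\qquad
    \hat g\mapsto(1_W\otimes\omega)(\hat g\otimes1_{\cF}).
  \end{equation*}
  It is bijective because the pairing $\omega$ is nondegenerate.
\end{proof}

\subsection{Winding}
We define $J\in\Nat(W)$ by
\begin{equation}\label{J-def}
  J_Y=m_{W,Y}(\theta_W\otimes1_Y)=\theta_{WY}\,(1_W\otimes\theta_Y^{-1}).
\end{equation}
For $g\in\End(WQ)$, with $Q$ arbitrary, we set
\begin{equation*}
  g^+=(1_W\otimes g)(c_{W,W}\otimes1_Q)\in\End(W\otimes WQ),
\end{equation*}
where the role of $Q$ is now played by $WQ$.

\begin{lemma}\label{lemma:winding}
  We have $\tr'_Wg^+=g(\theta_W\otimes1_Q)$ and $\EE(g^+)=J\,\EE(g)$.
\end{lemma}

\begin{proof}
  The first formula follows from $\tr'_Wc_{W,W}=\theta_W$. For the
  second, the hexagon identities give
  \begin{equation*}
    \beta(g^+)=(1_W\otimes c_{W,Y}\otimes1_Q)\,(1_W\otimes\beta(g))\,
    (c_{WY,W}\otimes1_Q).
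  \end{equation*}
  We take $\tr_Q$ and move $\EE(g)_Y$ through $c_{WY,W}$ by naturality.
  The result is $\gamma\,(\EE(g)_Y\otimes1_W)$, where, by the braid
  relation,
  \begin{equation}\label{gamma}
    \gamma=(1_W\otimes c_{W,Y})\,c_{WY,W}
    =(c_{Y,W}\otimes1_W)(1_Y\otimes c_{W,W})(c_{W,Y}\otimes1_W).
  \end{equation}
  It remains to note that
  $\tr_W\gamma=c_{Y,W}(1_Y\otimes\theta_W)c_{W,Y}=J_Y$.
\end{proof}

\subsection{Rotations}
\subsubsection{}
For objects $P$ and $X'$ and for $n\geq1$, let
\begin{equation*}
  \rho_n=(1_{P^{n-1}}\otimes m_{P,X'})\,(c_{P,P^{n-1}}\otimes1_{X'})\,
  (\theta_P\otimes1)\in\End(P^nX').
\end{equation*}
This moves the first copy of $P$ to the last place and takes it once
around~$X'$. The braid group identity
$\sigma_2\sigma_1^2\sigma_2\sigma_1=\sigma_2^2\sigma_1\sigma_2^2$ gives
\begin{equation}\label{braid}
  m_{AB,X'}\,(c_{B,A}\otimes1_{X'})
  =(1_A\otimes m_{B,X'})(c_{B,A}\otimes1_{X'})(1_B\otimes m_{A,X'})
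\end{equation}
for any $A$ and $B$. Together with the balancing identity, this yields,
by induction on $r$,
\begin{equation}\label{rho-power}
  \rho_n^r=(1_{P^{n-r}}\otimes m_{P^r,X'})\,
  (c_{P^r,P^{n-r}}\otimes1_{X'})\,(\theta_{P^r}\otimes1),
  \qquad1\leq r\leq n.
\end{equation}
In particular, $\rho_n^n=\theta_{P^nX'}(1\otimes\theta_{X'}^{-1})$.

For one more object $X$, we let $\rho_n$ act on $\Hom(P^nX'X,\one)$ by
composition. Any $f:AX\to\one$ satisfies
$f(\theta_A\otimes1)=f(1\otimes\theta_X)$. For simple $X$ and $X'$, the
operator $\rho_n^n$ therefore acts as the scalar
$\theta_X^{\vphantom{1}}\theta_{X'}^{-1}$, and
\begin{equation}\label{rho-order}
  (\rho_n^N)^n=1\quad\text{on}\quad\Hom(P^nX'X,\one).
\end{equation}

\begin{prop}\label{prop:trace}
  Let $P$ be projective, $r\geq1$, $W=P^r$, and $U=\EE(c_{W,P})$, where
  $c_{W,P}$ is regarded as an endomorphism of $WP=P^{r+1}$. Let
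  $D^{X',X}\in\Nat(W)$ be given by
  \begin{equation*}
    D^{X',X}_Y=(\HH_{X'})_{WY}\,\bigl(1_W\otimes(\HH_X)_Y\bigr).
  \end{equation*}
  Then for $n=kr+1$ with $k\geq0$,
  \begin{equation}\label{trace-formula}
    \Tr\bigl(\rho_n^r\bigm|\Hom(P^nX'X,\one)\bigr)
    =\ell_W\bigl(J^k\,U\,D^{X',X}\bigr).
  \end{equation}
  For $r=1$, we have $U=J$.
\end{prop}

\begin{proof}
  For $k\geq0$, we set $Q_k=P^{kr+1}X'X$, which is projective, and
  \begin{equation*}
    g_k=(1_{P^{kr+1}}\otimes m_{W,X'}\otimes1_X)\,
    (c_{W,P^{kr+1}}\otimes1_{X'X})\in\End(WQ_k).
  \end{equation*}
  Then $g_{k+1}=g_k^+$. We show that the two sides
  of~\eqref{trace-formula} are $\lambda(g_k)$ and $\ell_W(\EE(g_k))$.

  For the left-hand side, we need $\tr'_Wg_k=\rho_n^r\otimes1_X$. If
  $k\geq1$, this follows from~\bref{lemma:winding}
  and~\eqref{rho-power}. For $k=0$, we omit the factor $1_X$ and write
  $W=PW'$. Closing the leftmost copy of $P$ in $g_0$ gives
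  $m_{PW',X'}(\theta_P\otimes1)(c_{W',P}\otimes1_{X'})$.
  By~\eqref{braid}, this is equal to
  \begin{equation*}
    (1_P\otimes m_{W',X'})(c_{W',P}\otimes1_{X'})\,(1_{W'}\otimes\rho_1).
  \end{equation*}
  The first two factors form $g_0$ with $r$ replaced by $r-1$, and
  induction gives $\tr'_Wg_0=\rho_1^r$.

  For the right-hand side, it suffices by~\bref{lemma:winding} to show
  that $\EE(g_0)=UD^{X',X}$. In $\beta(g_0)$, the line $X$ only
  encircles $Y$, and closing it gives the factor
  $1_W\otimes(\HH_X)_Y$. What remains is
  \begin{equation*}
    (1_W\otimes c_{P,Y}\otimes1_{X'})\,(1_P\otimes m_{WY,X'})\,
    (c_{WY,P}\otimes1_{X'}).
  \end{equation*}
  Closing $X'$ replaces the middle factor with
  $1_P\otimes(\HH_{X'})_{WY}$, which we move through $c_{WY,P}$. Closing
  $P$ then gives $U_Y(\HH_{X'})_{WY}$, as required.

  The last statement is the equality $\tr_W\gamma=J_Y$ for $\gamma$
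  in~\eqref{gamma}.
\end{proof}

\section{Existence of Jordan cells}\label{sec:existence}
In this section, we reduce the trace formula modulo primes and
prove~\bref{thm:blocks}, \bref{cor:voa}, and~\bref{thm:exponent}. We use
the Grothendieck ring $\Gr$, the ring $\KK$ of virtual projectives, the
Cartan map $x\mapsto\bar x$ between them, and the perfect pairing
$\langle P,X\rangle=\dim\Hom(PX,\one)$; see~\bref{app:rings}.

We let $\zeta_p$ be a primitive $p$th root of unity, with $p$ prime. If
a linear operator $A$ satisfies $A^p=1$, then
\begin{equation}\label{cong}
  \Tr A\equiv\Tr1\pmod{1-\zeta_p}.
\end{equation}
Also, because $\KK$ is commutative, any $x=\sum_ix_iP_i$ with
$x_i\in\oZ$ satisfies
\begin{equation}\label{frob}
  x^p\equiv\sum_ix_iP_i^p\pmod{p\KK}.
\end{equation}

\subsection{Proof of~\bref{thm:blocks}}
We assume that $\theta$ is diagonalizable on $b$, so that
$\theta^Ne_b=e_b$. By~\bref{lemma:separate}, there is a primitive
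idempotent
\begin{equation*}
  y=\sum_iy_iL_i\in\Gr_{\oC}\qquad\text{with}\qquad\HH_y=e_b.
\end{equation*}
Because $\Gr_{\oC}$ is a finite-dimensional commutative algebra defined
over $\mathbb{Q}$, the $y_i$ lie in a number field~$F$.

\subsubsection{Periodicity}
Let $P$ be projective. We apply~\bref{prop:trace} with $r=N$, $X'=L_i$,
and $X=L_j$, and sum with the weights $y_iy_j$. The component at $Y$ of
$D=\sum_{i,j}y_iy_jD^{L_i,L_j}$ is
\begin{equation*}
  D_Y=(e_b)_{WY}\,\bigl(1_W\otimes(e_b)_Y\bigr).
\end{equation*}
The last expression in~\eqref{J-def} shows that $J$ is central in
$\Nat(W)$ and that $J^ND=D$. Therefore, the sum
\begin{equation*}
  \sum_{i,j}y_iy_j\Tr\bigl(\rho_n^N\bigm|\Hom(P^nL_iL_j,\one)\bigr)
\end{equation*}
has the same value for all $n\equiv1\pmod{N^2}$.

\subsubsection{The congruence}
For $n=1$, each trace in this sum is a dimension by~\eqref{rho-order}.
The sum is then $\langle P,y^2\rangle=\langle P,y\rangle$.

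We next take $n=p\equiv1\pmod{N^2}$ to be a prime not dividing the
denominators of the $y_i$. Let $\mathfrak p$ be a prime of $F(\zeta_p)$
above $p$. By~\eqref{rho-order} and~\eqref{cong}, the sum is congruent
to $\langle P^p,y\rangle$ modulo $\mathfrak p$. Using this for $P=P_i$
and applying~\eqref{frob}, we obtain
\begin{equation}\label{main-cong}
  \langle x^p,y\rangle\equiv\langle x,y\rangle\pmod{\mathfrak p}
  \qquad\text{for all }x\in\KK.
\end{equation}
If $x$ is nilpotent, then $x^p=0$ for large $p$. By Dirichlet's theorem,
the algebraic number $\langle x,y\rangle$ is then divisible by primes
above infinitely many $p$, and hence is zero.

Let $\cN$ be the set of nilpotent elements of $\KK_{\oC}$. In
characteristic zero, it is spanned by the nilpotent elements of $\KK$.
We have thus shown that $\langle\cN,y\rangle=0$.

\subsubsection{Conclusion of the proof}
The space $\cN$ is a $\Gr$-submodule. For $x\in\cN$ and any $X$, we
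therefore have $\langle xy,X\rangle=\langle xX,y\rangle=0$. Because the
pairing is perfect, $\cN y=0$. For the same reason, $\KK_{\oC}\,y\neq0$.

We choose a nonzero $x\in\KK_{\oC}\,y$. Then $xy=x$, and so
$x\notin\cN$. Since $x^{k+1}=x\,\bar x^k$, the element $\bar x$ of the
local algebra $\Gr_{\oC}\,y$ is not nilpotent, and is therefore
invertible in it. It follows that $\HH_{\bar x}$ is invertible on~$b$.

Now let $L$ be a simple object of $b$. We have found that
$(\HH_P)_L\neq0$ for some projective $P$. This automorphism of $L$
factors through the projective object $LPP^*$, and hence $L$ is
projective. Thus $b$ is semisimple.

If $b$ is the block of $\one$, then $\one$ is projective, and so is
every object. This proves the last statement of the theorem.\qed

\subsection{Proof of~\bref{cor:voa}}
The category $\cC$ of grading-restricted generalized $V$-modules is a
finite abelian braided monoidal category~\cite{H}. For $V$ as in the
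corollary, McRae proved that if $\cC$ is rigid, then it is a
factorizable ribbon category~\cite{McR}. It is thus modular, with
$\theta=e^{2\pi iL_0}$.

Let $\nu$ be the nilpotent part of $L_0$. Then
$\theta^N=e^{2\pi iN\nu}$, and so $\theta$ and $L_0$ have Jordan cells
of the same sizes. Statement (1) is now~\bref{thm:blocks}.

For (2), let $G$ be a projective generator. Gui and Zhang~\cite{GZ}
proved that the pseudotrace construction
\begin{equation*}
  \varphi\mapsto Z_\varphi(v,\tau)=\Tr^{\varphi}_G\bigl(o(v)\,q^{L_0-c_V/24}\bigr)
\end{equation*}
is an isomorphism from the symmetric linear functionals on $\End(G)$ to
the torus amplitudes; here, $c_V$ is the central charge. The powers of
$\tau$ come from the factor $e^{2\pi i\tau\nu}$, and hence do not exceed
$h-1$. We take $\varphi$ to be the modified trace $t_G$
(see~\bref{app:modified}). The coefficient of $\tau^{h-1}$ in
$Z_\varphi$ is then a nonzero multiple of $Z_{\varphi'}$, where
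$\varphi'=t_G(\nu^{h-1}\,\cdot\,)$. This functional is nonzero because
$t_G$ is nondegenerate, and therefore $Z_{\varphi'}\neq0$.

Statement (3) follows from (1) and (2), because a $C_2$-cofinite algebra
is rational exactly when $\cC$ is semisimple~\cite{McR}.\qed

\subsection{Proof of~\bref{thm:exponent}}
We no longer assume that $\cC$ has a twist, and suppose that $m^N=1$.

\subsubsection{The trace formula without a twist}
We replace $\tr$ and $\tr'$ in the definitions of $\EE$ and $\lambda$
with the closures $\cl$ and $\cl'$ in~\bref{app:traces}.
Lemma~\bref{lemma:closing} remains valid, with $\theta_G$ omitted from
its proof. We redefine
\begin{equation*}
  g^+=(1_W\otimes g)(c_{W,W}\otimes1_Q)(1_W\otimes m_{W,Q}).
\end{equation*}
By~\eqref{cl-product}, the extra monodromy is exactly what is needed for
closing $Q$ and $W$ one after the other. By~\eqref{cl-curl}, the proof
of~\bref{lemma:winding} now gives
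\begin{equation*}
  \cl'_Wg^+=g\,m_{W,Q},\qquad\EE(g^+)_Y=m_{W,Y}\,\EE(g)_Y.
\end{equation*}

Let $\delta_n=c_{P,P^{n-1}}$, and let
$\Delta_n=\delta_n^n=m_{P,P^{n-1}}(1_P\otimes\Delta_{n-1})$ be the full
twist braid on $P^n$. We start with $W=P$, $Q=\one$, and $g=1_P$, and
apply $g\mapsto g^+$ a total of $n$ times. The result is
$c_{P,P^n}(1_P\otimes\Delta_n)$, whose left closure is
$\delta_n\Delta_n$. For projective $P$, we thus obtain
\begin{equation}\label{trace-braided}
  \Tr\bigl(\delta_n^{n+1}\bigm|\Hom(P^n,\one)\bigr)
  =\ell_P\bigl(m_{P,-}^n\bigr),\qquad n\geq1.
\end{equation}

\subsubsection{The congruence}
Let $P$ be an indecomposable projective and let $p\equiv1\pmod N$ be
prime. Let $A$ be the operator $\delta_p^{p+1}$ on $\Hom(P^p,\one)$.
Comparing $n=p$ with $n=1$ in~\eqref{trace-braided} gives
$\Tr A=\langle P,\one\rangle$.

The braid $\Delta_p$ is a product of commuting monodromies. Hence,
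$\Delta_p^N=1$ and $A^p=\Delta_p^2$. By~\eqref{vartheta}, $\Delta_p^2$
acts on $\Hom(P^p,\one)$ as the inverse of $\vartheta_P^{\otimes p}$.
Because $P$ is indecomposable, $\vartheta_P$ has a single eigenvalue.
This eigenvalue is $1$ if $P$ is the projective cover of~$\one$.

The operator $A^p$ thus has finite order and a single eigenvalue, and is
therefore a scalar $\varepsilon$ with $\varepsilon^N=1$. Then
$(A/\varepsilon)^p=1$, and~\eqref{cong} gives
\begin{equation*}
  \langle P,\one\rangle\equiv\varepsilon\,\langle P^p,\one\rangle
  \pmod{1-\zeta_p}.
\end{equation*}
Here, either $\langle P,\one\rangle=0$ or $\varepsilon=1$. In both
cases, $\langle P,\one\rangle\equiv\langle P^p,\one\rangle\pmod p$. As
before, \eqref{frob} and Dirichlet's theorem imply that
\begin{equation}\label{N-one}
  \langle\cN,\one\rangle=0.
\end{equation}

\subsubsection{A nilpotent element}
We suppose that $\cC$ is not semisimple. The following construction is
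the one that proves the degeneracy of the Cartan matrix in~\cite{Lo,EO}.

The function $d(X)=\cl_X(1_X)$ is additive on exact sequences, and
$d(\one)=1$. It vanishes on projectives, because $d(P)\neq0$ would make
$\one$ a direct summand of $PP^*$. We set
\begin{equation*}
  x=\sum_jd(L_j)\,P_j^*\in\KK_{\oC}.
\end{equation*}
For each $i$, we have
\begin{equation*}
  \sum_jd(L_j)\dim\Hom(P_i^*,P_j^*)
  =\sum_jd(L_j)\dim\Hom(P_j,P_i)=d(P_i)=0.
\end{equation*}
The $P_i^*$ range over all indecomposable projectives, and hence
$\bar x=0$. Therefore, $x^2=x\bar x=0$.

On the other hand, $\cC$ is unimodular, which means that the projective
cover of $\one$ is self-dual. Hence,
$\langle x,\one\rangle=d(\one)=1$. This contradicts~\eqref{N-one} and
proves the first statement of the theorem.

\subsubsection{Hopf algebras}
Semisimplicity and the exponent of a Hopf algebra $H$ in characteristic
zero are unchanged under field extensions, and $H$ is defined over a
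finitely generated field. We can therefore work over~$\oC$.

The exponent of $H$ in the sense of~\cite{EG} is the order of
$\mathscr{R}_{21}\mathscr{R}$, where $\mathscr{R}$ is the $R$-matrix of
the double $D(H)$ \cite[Sec.~2]{EG}. The category of $D(H)$-modules is
nondegenerate. If the exponent is finite, then $D(H)$ is semisimple by
what we have just proved, and so is~$H$.

The exponent in the sense of~\cite{Ka} is the least $M\geq1$ such that
the map
\begin{equation*}
  \mathsf{P}_M(u)=u_{(1)}u_{(2)}\cdots u_{(M)}
\end{equation*}
is equal to $u\mapsto\epsilon(u)1$. In this case, the rotation can be
written explicitly. The Connes--Moscovici operator on $H^{\otimes k}$ is
\begin{equation*}
  A(u_1\otimes\dots\otimes u_k)
  =S(u_1)\cdot(u_2\otimes\dots\otimes u_k\otimes1),
\end{equation*}
where $S(u_1)$ acts through the iterated coproduct. It satisfies
$A^{k+1}=(S^2)^{\otimes k}$ \cite{CM}. The antipode has finite order,
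and hence so does~$A$. Taking the trace over the last $k-1$ factors
gives $\Tr A=\Tr(\mathsf{P}_k\circ S)$.

We choose a prime $p\equiv1\pmod M$ and set $k=p-1$. Then
$\mathsf{P}_k$ is a convolution power of $\mathsf{P}_M$, and so
$\Tr A=1$. Therefore,
\begin{equation*}
  1=(\Tr A)^p\equiv\Tr A^p=(\Tr S^2)^{p-1}\pmod p
\end{equation*}
in the ring of algebraic integers. Thus $\Tr S^2\neq0$, and $H$ is
semisimple by the Larson--Radford theorem~\cite{LR}.\qed

\section{The size of Jordan cells}\label{sec:size}
In this section, we prove~\bref{thm:size}. The trace formula shows that
the indicators grow no faster than $n^{2h-2}$, and we exhibit a virtual
projective whose indicators are proportional to $n^\varkappa$. It is a
Koszul complex. The calculation is modeled on that of Adams operations
in commutative algebra~\cite{GS,BMTW}. We can assume that
$\varkappa\geq1$.

\subsection{The upper bound}
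Let $\sigma_n=c_{P,P^{n-1}}(\theta_P\otimes1)$, which is $\rho_n$ for
$X'=\one$. For projective $P$, we set
\begin{equation*}
  \psi_n(P,X)=\Tr\bigl(\sigma_n\bigm|\Hom(P^n,X)\bigr).
\end{equation*}
By~\bref{prop:trace} with $r=1$, applied to a dual of $X$, we have
$\psi_n(P,X)=\ell_P(J^nD)$ with $D$ independent of~$n$.

By~\eqref{J-def}, $J^N$ is a product of two commuting unipotent
operators $u$, each satisfying $(u-1)^h=0$. Hence, $(J^N-1)^{2h-1}=0$.
It follows that \emph{for $n\equiv1\pmod N$, the indicator $\psi_n(P,X)$
is a polynomial in $n$ of degree at most $2h-2$.}

\subsection{Koszul complexes}
We choose a homogeneous system of parameters
$z_1,\dots,z_\varkappa\in R$, all of the same even degree $a>0$. Each
$M_X=\Ext^\bullet(\one,X)$ is a finitely generated module over
$\oC[z_1,\dots,z_\varkappa]$. Therefore,
$(1-t^{-a})^\varkappa\pi_X(t)$ is a Laurent polynomial, and we let
$e(X)$ be its value at $t=-1$. The assumption of the theorem is that
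$e(X)\neq0$ for some~$X$.

Let $C_i$ be a bounded complex that fits into a distinguished triangle
\begin{equation*}
  \one\longrightarrow C_i\longrightarrow\one[1-a]
  \xrightarrow{\ z_i\ }\one[1],
\end{equation*}
and let $C=C_1\otimes\dots\otimes C_\varkappa$. The braiding and the
twist extend to complexes, with the usual signs, and so $\sigma_n$ acts
on~$C^{\otimes n}$.

\begin{lemma}\label{lemma:koszul}
  For every $X$ and $n\geq1$, the space $\Ext^\bullet(C^{\otimes n},X)$
  is finite-dimensional, and the supertrace of $\sigma_n$ on it is
  $n^\varkappa e(X)$.
\end{lemma}

\begin{proof}
  The cohomology of $C_i$ is $\one$ in degrees $0$ and $a-1$. Because
  the tensor product is exact, the cohomology of $C^{\otimes n}$ is
  $\one\otimes\bigwedge(\oC^\varkappa\otimes\oC^n)$, with the generators
  in the odd degree $a-1$. The braiding and the twist are trivial on
  $\one$, and hence $\sigma_n$ acts on this cohomology through the
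  cyclic permutation of~$\oC^n$.

  The canonical filtration of $C^{\otimes n}$ gives a
  $\sigma_n$-equivariant spectral sequence with finitely many rows,
  \begin{equation*}
    E_2=M_X\otimes\bigwedge(\xi_{il})\ \Longrightarrow\
    \Ext^\bullet(C^{\otimes n},X),
  \end{equation*}
  where the $\xi_{il}$, $1\leq i\leq\varkappa$, $1\leq l\leq n$, have
  degree $1-a$. The first differential that can be nonzero is $d_a$. It
  is the composition with the extension classes between consecutive
  cohomology objects. The canonical filtration is the product of the
  two-step filtrations of the factors $C_i$, whose extension classes are
  the $z_i$. By the Leibniz rule, $d_a$ is therefore the multiplication
  by
  \begin{equation*}
    \sum_{i=1}^\varkappa z_i\,(\xi_{i1}+\dots+\xi_{in}).
  \end{equation*}

  We decompose $\oC^n=\oC\oplus\oC^n_0$ into the invariant line and its
  invariant complement. Then $(E_a,d_a)$ is the tensor product of two
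  complexes. One is the Koszul complex of $z_1,\dots,z_\varkappa$ on
  $M_X$, on which $\sigma_n$ acts trivially. The other is
  $\bigwedge(\oC^\varkappa\otimes\oC^n_0)$ with the zero differential.

  The Koszul complex has finite-dimensional cohomology. Its differential
  preserves the grading in which $\Ext^s\otimes\bigwedge^j$ has degree
  $s-ja$. The alternating sum over $j$ of the Poincar\'e series for this
  grading is $(1-t^{-a})^\varkappa\pi_X(t)$. Hence, the Euler
  characteristic with respect to the total degree is $e(X)$. The
  supertrace of $\sigma_n$ on the second factor is
  \begin{equation*}
    \det\bigl(1-\sigma_n\bigm|\oC^n_0\bigr)^\varkappa
    =\prod_{l=1}^{n-1}\bigl(1-e^{2\pi il/n}\bigr)^\varkappa=n^\varkappa.
  \end{equation*}
  Thus $E_{a+1}$ is finite-dimensional, with the supertrace
  $n^\varkappa e(X)$. The remaining differentials do not change the
  supertrace.
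\end{proof}

\subsection{Proof of~\bref{thm:size}}
By~\bref{lemma:koszul} with $n=1$, the space $\Ext^\bullet(C,L)$ is
finite-dimensional for every simple $L$. The minimal projective
resolution of $C$ is therefore bounded. We replace $C$ with this
resolution and let $C^{(s)}$ denote its terms.

The supertrace in~\bref{lemma:koszul} can now be computed on the complex
$\Hom(C^{\otimes n},X)$. The operator $\sigma_n$ cyclically permutes the
summands $C^{(s_1)}\otimes\dots\otimes C^{(s_n)}$, and so only those
with $s_1=\dots=s_n=s$ contribute. Such a summand has degree $ns$, and
the braiding of complexes adds the sign $(-1)^{s(n-1)}$. Therefore,
\begin{equation*}
  \sum_s(-1)^s\psi_n(C^{(s)},X)=n^\varkappa e(X).
\end{equation*}
For $n\equiv1\pmod N$, the left-hand side is a polynomial of degree at
most $2h-2$. Choosing $X$ with $e(X)\neq0$, we obtain
$\varkappa\leq2h-2$.\qed

\section{Conclusions}
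For models described by finite modular tensor categories, the two
meanings of the word ``logarithmic'' coincide, and they do so in each
block separately. The absence of $\tau$ from the torus amplitudes is
therefore a genuine test of rationality. The degree in $\tau$ measures
the Jordan cells, as was anticipated in~\cite{S}, and
Theorem~\bref{thm:size} shows that it also controls the growth of
extensions of the vacuum module.

We have not proved an upper bound for $h$. The examples suggest the
equality $h=1+\varkappa/2$, and it would be interesting to know whether
it always holds and whether the assumption on the pole at $t=-1$ is
automatic. We also do not know whether \emph{every} reducible
indecomposable projective object carries a Jordan cell; our argument
only gives one such object in each nonsemisimple block.

Finiteness and rigidity are both used in~\bref{lemma:closing}. Our
results therefore do not apply to the $(p,p')$ triplet models, whose
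categories are not rigid, nor to models with infinitely many simple
modules. The logarithmic parafermions of~\cite{S} are presumably of the
second kind. Extending the trace formula to them would require an
infinite version of the coend, and the integral terms in their modular
transformations may indicate what it should be.

\appendix
\section{Tensor-category conventions}\label{app:conv}
The facts in this appendix are standard; see~\cite{EGNO,KL}. We take
$\cC$ to be strict. The tensor product is exact. Projective objects are
injective, and they form a tensor ideal closed under duals. The duality
morphisms are $\ev_X:X^*X\to\one$ and $\coev_X:\one\to XX^*$.

\subsection{Closures and partial traces}\label{app:traces}
For $f:AQ\to BQ$ and $f':QA\to QB$, we set
\begin{align*}
  \cl_Qf&=(1_B\otimes\ev_Q\,c_{Q,Q^*})(f\otimes1_{Q^*})(1_A\otimes\coev_Q),\\
  \cl'_Qf'&=(\ev_Q\otimes1_B)(1_{Q^*}\otimes f')
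  (c_{Q,Q^*}\coev_Q\otimes1_A).
\end{align*}
Both operations are cyclic in $Q$. The naturality of the braiding and
the duality axioms give
\begin{equation}\label{cl-curl}
  \cl_Qc_{Q,Q}=\cl'_Qc_{Q,Q}=1_Q.
\end{equation}
The Drinfeld isomorphism $u_X:X\to X^{**}$ satisfies
$u_{XY}\,m_{X,Y}=u_X\otimes u_Y$ \cite[Sec.~8.9]{EGNO}. Equivalently,
\begin{equation}\label{cl-product}
  \cl_{QQ'}\bigl(f\,(1\otimes m_{Q,Q'})\bigr)=\cl_Q\cl_{Q'}f.
\end{equation}
If $\tilde u$ is the Drinfeld isomorphism for the reverse braiding, then
$\vartheta=u^{-1}\tilde u\in\cZ$ satisfies
\begin{equation}\label{vartheta}
  \vartheta_{XY}=m_{X,Y}^2(\vartheta_X\otimes\vartheta_Y),\qquad
  \vartheta_{\one}=1.
\end{equation}

In the ribbon case, we have the balancing identity
$\theta_{XY}=m_{X,Y}(\theta_X\otimes\theta_Y)$, and the partial traces
are
\begin{equation*}
  \tr_Qf=\cl_Q\bigl(f(1\otimes\theta_Q)\bigr),\qquad
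  \tr'_Qf'=\cl'_Q\bigl(f'(\theta_Q\otimes1)\bigr).
\end{equation*}
They satisfy $\tr_{QQ'}=\tr_Q\tr_{Q'}$, \ $\tr'_{QQ'}=\tr'_{Q'}\tr'_Q$,
and $\tr_Qc_{Q,Q}=\tr'_Qc_{Q,Q}=\theta_Q$.

Closures and partial traces are additive. That is, if $f$ respects a
filtration of $Q$, then its closure is the sum of the closures of the
morphisms induced on the quotients.

\subsection{The coend}\label{app:coend}
The coend $\cF=\int^QQ^*Q$ comes with a universal dinatural family
$\iota_Q:Q^*Q\to\cF$. For a projective generator $G$, the map $\iota_G$
identifies $\cF$ with the quotient of $G^*G$ by the images of
$a^*\otimes1-1\otimes a$, $a\in\End(G)$ \cite[Ch.~5]{KL}. The pairing
$\omega:\cF\cF\to\one$ is defined by
\begin{equation*}
  \omega(\iota_Q\otimes\iota_Y)
  =(\ev_Q\otimes\ev_Y)(1_{Q^*}\otimes m_{Q,Y^*}\otimes1_Y).
\end{equation*}
The braiding is called nondegenerate if $\omega$ is nondegenerate. This
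is equivalent to factorizability, and to the triviality of the M\"uger
center~\cite{Sh2}. It implies that $\cC$ is unimodular
\cite[Sec.~8.10]{EGNO}.

\subsection{Grothendieck rings and Hopf links}\label{app:rings}
The Grothendieck ring $\Gr$ has the basis $L_i$. The split Grothendieck
group $\KK$ of projectives has the basis $P_i$. It is a $\Gr$-module and
a commutative ring, possibly without a unit. The Cartan map $\KK\to\Gr$
is written as $x\mapsto\bar x$, and $xx'=x\,\overline{x'}$. The pairing
$\langle P,X\rangle=\dim\Hom(PX,\one)$ between $\KK$ and $\Gr$ is
perfect and satisfies $\langle xX,Y\rangle=\langle x,XY\rangle$. The
subscript $\oC$ denotes complexification.

For modular $\cC$, the open Hopf links
\begin{equation*}
  (\HH_X)_Y=\tr_X m_{Y,X}
\end{equation*}
define an algebra homomorphism $\HH:\Gr_{\oC}\to\cZ$.

\subsection{The modified trace}\label{app:modified}
For modular $\cC$, there are linear maps $t_P:\End(P)\to\oC$, defined
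for projective $P$, with the following properties~\cite{GR}. They are
cyclic, they satisfy $t_{PX}=t_P\circ\tr_X$, and the pairings
$(f,f')\mapsto t_P(ff')$ are nondegenerate.

\section{Hopf links separate the blocks}\label{app:blocks}
Here, $\cC$ is modular. Each algebra $\cZ e_b$ is local, and so an
element of $\cZ$ has a single eigenvalue on each block. The eigenvalue
of $\HH_X$ on $b$ defines a character $\chi_b$ of $\Gr_{\oC}$. Hopf
links of projective objects, which enter the proof below, were studied
in~\cite{GR}.

\begin{Lemma}\label{lemma:separate}
  The characters $\chi_b$ are pairwise distinct. Consequently, the
  primitive idempotent $y\in\Gr_{\oC}$ with $\chi_b(y)=1$ satisfies
  $\HH_y=e_b$.
\end{Lemma}

\begin{proof}
  For $x\in\KK_{\oC}$, we write $\HH_x$ for $\HH_{\bar x}$. To an
  endomorphism $g$ of a projective object $Q'$, we assign the class
  \begin{equation*}
    [g]=\sum_i\Tr\bigl(g\bigm|\Hom(Q',L_i)\bigr)\,P_i
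    =\sum_\alpha\alpha\,Q'_\alpha\in\KK_{\oC},
  \end{equation*}
  where $Q'_\alpha$ is the summand on which $g-\alpha$ is nilpotent. The
  first expression shows that $[g]$ is linear and cyclic in $g$. The
  second shows that $[1_X\otimes g]=X[g]$. By the additivity of partial
  traces, the nilpotent part of $g$ does not contribute to
  $\tr_{Q'}(m_{Y,Q'}(1_Y\otimes g))$, which is therefore equal to
  $(\HH_{[g]})_Y$. We apply this to $Q'=WQ$ and close $Q$ first, with the
  result
  \begin{equation}\label{link-E}
    (\HH_{[g]})_Y=\tr_W\bigl(c_{W,Y}\,\EE(g)_Y\,c_{Y,W}\bigr).
  \end{equation}

  \emph{Step 1. For each $z\in\cZ$, there is $z^\flat\in\Gr_{\oC}$ such
  that $z\,\HH_x=\HH_{z^\flat}\HH_x$ for all $x\in\KK_{\oC}$.}

  For a projective $W$, we use~\bref{lemma:closing} to choose
  $g\in\End(WG)$ with $\EE(g)_Y=1_W\otimes z_Y$, and set $T_z(W)=[g]$.
  The class $[g]$ is cyclic, and so it is independent of the choice of
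  $g$ by the same lemma. The map $T_z$ is additive in $W$. It commutes
  with the action of $\Gr$ because $\EE(1_X\otimes g)=1_X\otimes\EE(g)$.

  The module $\KK_{\oC}$ is dual to the regular module of the
  commutative algebra $\Gr_{\oC}$. Hence, its endomorphism $T_z$ is the
  multiplication by some $z^\flat\in\Gr_{\oC}$. Finally, \eqref{link-E}
  gives $\HH_{T_z(W)}=z\,\HH_W$.

  \emph{Step 2. For each block $b$, there is $x\in\KK_{\oC}$ with
  $e_b\HH_x\neq0$.}

  Because the modified trace is nondegenerate, there is
  $\Lambda\in\cZ$ such that
  \begin{equation*}
    t_P(\Lambda_Pf)=\Tr\bigl(f\bigm|\Hom(P,\one)\bigr)
  \end{equation*}
  for all projective $P$ and all $f\in\End(P)$. We take a nonzero
  projective $P$ in $b$ and set $W=P^*$. By~\bref{lemma:closing}, there
  is $g$ with $\EE(g)_Y=c_{W,Y}^{-1}\Lambda_{YW}\,c_{Y,W}^{-1}$. Then
  \eqref{link-E} gives
  \begin{equation*}
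    t_P\bigl((\HH_{[g]})_P\bigr)=t_{PW}(\Lambda_{PW})
    =\dim\Hom(PP^*,\one)\neq0.
  \end{equation*}

  \emph{Step 3.} We apply Step~1 to $z=e_b$. The element
  $e_b-\HH_{z^\flat}$ annihilates all the $\HH_x$. By Step~2, it is not
  invertible on any block, and so all its eigenvalues are zero. Thus
  $\chi_{b'}(z^\flat)=\delta_{b,b'}$, and the characters are distinct.

  For $y$ as in the lemma, $\HH_y$ is then an idempotent of $\cZ$ with
  the eigenvalue $1$ on $b$ and $0$ on the other blocks. It is therefore
  equal to~$e_b$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Gu} V.~Gurarie, \emph{Logarithmic operators in conformal field
theory}, Nucl. Phys. B410 (1993).

\bibitem{Fl} M.~Flohr, \emph{On modular invariant partition functions of
conformal field theories with logarithmic operators}, Int. J. Mod. Phys.
A11 (1996).

\bibitem{FGST} B.L.~Feigin, A.M.~Gainutdinov, A.M.~Semikhatov, and
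I.Yu.~Tipunin, \emph{Modular group representations and fusion in
logarithmic conformal field theories and in the quantum group center},
Commun. Math. Phys. 265 (2006).

\bibitem{FGST2} B.L.~Feigin, A.M.~Gainutdinov, A.M.~Semikhatov, and
I.Yu.~Tipunin, \emph{Kazhdan--Lusztig correspondence for the
representation category of the triplet $W$-algebra in logarithmic CFT},
Theor. Math. Phys. 148 (2006).

\bibitem{S} A.M.~Semikhatov, \emph{Higher string functions, higher-level
Appell functions, and the logarithmic $\widehat{s\ell}(2)_k/u(1)$ CFT
model}, Commun. Math. Phys. 286 (2009).

\bibitem{Mi} M.~Miyamoto, \emph{Modular invariance of vertex operator
algebras satisfying $C_2$-cofiniteness}, Duke Math. J. 122 (2004).

\bibitem{GZ} B.~Gui and H.~Zhang, \emph{How are pseudo-$q$-traces
related to (co)ends?}, arXiv:2508.04532.

\bibitem{McR} R.~McRae, \emph{On rationality for $C_2$-cofinite vertex
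operator algebras}, arXiv:2108.01898.

\bibitem{WY} H.~Wang and J.~Yang, \emph{Equivalence between rationality
and modular invariance under $C_2$-cofiniteness}, arXiv:2610.36565.

\bibitem{AM} D.~Adamovi\'c and A.~Milas, \emph{Lattice construction of
logarithmic modules for certain vertex operator algebras}, Selecta Math.
15 (2009).

\bibitem{AV} D.~Adamovi\'c and I.~Vukorepa, \emph{A $C_2$-cofinite
non-rational principal $W$-algebra of type $D_4$}, arXiv:2611.28661.

\bibitem{CG} T.~Creutzig and T.~Gannon, \emph{Logarithmic conformal
field theory, log-modular tensor categories and modular forms},
arXiv:1605.04630.

\bibitem{EG} P.~Etingof and S.~Gelaki, \emph{On the exponent of
finite-dimensional Hopf algebras}, Math. Res. Lett. 6 (1999).

\bibitem{Ka} Y.~Kashina, \emph{On the order of the antipode of Hopf
algebras in ${}^H_H\mathcal{YD}$}, Commun. Algebra 27 (1999).

\bibitem{LZ} K.~Li and S.~Zhu, \emph{On the exponent of
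finite-dimensional non-cosemisimple Hopf algebras}, Commun. Algebra 47
(2019).

\bibitem{Ba} P.~Bantay, \emph{The Frobenius--Schur indicator in
conformal field theory}, Phys. Lett. B394 (1997).

\bibitem{NS} S.-H.~Ng and P.~Schauenburg, \emph{Congruence subgroups and
generalized Frobenius--Schur indicators}, Commun. Math. Phys. 300
(2010).

\bibitem{KSZ} Y.~Kashina, Y.~Sommerh\"auser, and Y.~Zhu, \emph{On higher
Frobenius--Schur indicators}, Mem. Amer. Math. Soc. 181 (2006).

\bibitem{KMN} Y.~Kashina, S.~Montgomery, and S.-H.~Ng, \emph{On the
trace of the antipode and higher indicators}, Israel J. Math. 188
(2012).

\bibitem{Sh1} K.~Shimizu, \emph{On indicators of Hopf algebras}, Israel
J. Math. 207 (2015).

\bibitem{EGNO} P.~Etingof, S.~Gelaki, D.~Nikshych, and V.~Ostrik,
\emph{Tensor Categories}, Amer. Math. Soc., 2015.

\bibitem{E} P.~Etingof, \emph{On Vafa's theorem for tensor categories},
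Math. Res. Lett. 9 (2002).

\bibitem{EO} P.~Etingof and V.~Ostrik, \emph{Finite tensor categories},
Moscow Math. J. 4 (2004).

\bibitem{Ru} I.~Runkel, \emph{A braided monoidal category for free
super-bosons}, J. Math. Phys. 55 (2014).

\bibitem{H} Y.-Z.~Huang, \emph{Cofiniteness conditions, projective
covers and the logarithmic tensor product theory}, J. Pure Appl. Algebra
213 (2009).

\bibitem{Lo} M.~Lorenz, \emph{Representations of finite-dimensional Hopf
algebras}, J. Algebra 188 (1997).

\bibitem{CM} A.~Connes and H.~Moscovici, \emph{Cyclic cohomology and
Hopf algebra symmetry}, Lett. Math. Phys. 52 (2000).

\bibitem{LR} R.G.~Larson and D.E.~Radford, \emph{Finite dimensional
cosemisimple Hopf algebras in characteristic $0$ are semisimple}, J.
Algebra 117 (1988).

\bibitem{GS} H.~Gillet and C.~Soul\'e, \emph{Intersection theory using
Adams operations}, Invent. Math. 90 (1987).

\bibitem{BMTW} M.K.~Brown, C.~Miller, P.~Thompson, and M.E.~Walker,
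\emph{Cyclic Adams operations}, J. Pure Appl. Algebra 221 (2017).

\bibitem{KL} T.~Kerler and V.V.~Lyubashenko, \emph{Non-Semisimple
Topological Quantum Field Theories for $3$-Manifolds with Corners},
Lect. Notes Math. 1765, Springer, 2001.

\bibitem{Sh2} K.~Shimizu, \emph{Non-degeneracy conditions for braided
finite tensor categories}, Adv. Math. 355 (2019).

\bibitem{GR} A.M.~Gainutdinov and I.~Runkel, \emph{Projective objects
and the modified trace in factorisable finite tensor categories},
Compositio Math. 156 (2020).

\end{thebibliography}

\end{document}
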